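# Fourier-uniform sets with superpolynomially few four-term progressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ruzsa asked whether, for every $C$, there are Fourier-uniform sets of density $\alpha$ whose density of four-term arithmetic progressions is less than $\alpha^C$. We show that there are. We deduce this from a colouring theorem: for fixed $k$, the set $\{1,\dots,N\}$ can be coloured with $\exp((\log N)^{9/10+o(1)})$ colours so that every $k$-term progression receives at least $k-1$ colours. This proves the conjecture of Deng, Tidor and Zhao on symmetrically coloured progressions. It also shows that the answer to Erdős Problem 160 is $\exp((\log N)^{\Theta(1)})$, where the best previous upper bound was $N^{1/4+o(1)}$. The proof develops the wildcard-filling construction of Lu and Peng.

## 1. Introduction

Write $[N]=\{1,\dots,N\}$. A *$k$-AP* of integers is a $k$-term arithmetic progression with nonzero difference. Logarithms are natural unless a base is shown.

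### The problems

**Ruzsa's question.** For $A\subseteq\mathbb Z/P\mathbb Z$, let
$$\Lambda_k(A)=\mathbb E_{x,d}\prod_{s=0}^{k-1}1_A(x+sd).$$
Let $\rho_k(\alpha)$ be the infimum of $\liminf\Lambda_k(A_P)$ over all sequences of sets $A_P\subseteq\mathbb Z/P\mathbb Z$ with $P\to\infty$ and $\|1_{A_P}-\alpha\|_{U^{k-2}}\to0$. Here $U^{k-2}$ is the Gowers norm. For $k=4$, the condition says that $A_P$ has density $\alpha+o(1)$ and all its nontrivial Fourier coefficients are $o(1)$.

Gowers conjectured that $\rho_4(\alpha)\ge\alpha^4$ and later disproved this [G]. Ruzsa [CL, Problem 3.2] asked whether $\rho_4(\alpha)$ tends to zero faster than every power of $\alpha$. Deng, Tidor and Zhao conjectured that this holds for $\rho_k$ for every $k\ge4$ [DTZ, Conjectures 1.4 and 1.12]. For odd $k$ they proved $\rho_k(\alpha)\le\alpha^{c_k\log(1/\alpha)}$. All even cases were left open.

**Symmetrically coloured progressions.** The same authors conjectured that $[N]$ has an $N^{o(1)}$-colouring with no 4-AP coloured $ABBA$, where $A=B$ is allowed [DTZ, Conjecture 1.6]. They showed that this would answer Ruzsa's question.

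**Erdős Problem 160** [EP]. Estimate the least number $h(N)$ of colours needed to colour $[N]$ so that every 4-AP receives at least three colours.

### Previous results

| Source | Colours avoiding $ABBA$ | Upper bound on $\rho_4(\alpha)$, $\alpha$ small |
|---|---|---|
| Gowers [G], Wolf [W] | | $\alpha^{4+c}$, with $c>0$ small |
| Deng–Tidor–Zhao [DTZ] | $O(N^{\log_{22}3})$ | $O(\alpha^{4.406})$ |
| Shi–Dong [SD], July 2026 | $O(N^{1/4})$ | $O_\varepsilon(\alpha^{5-\varepsilon})$ |

Using an observation of Hunter, Shi and Dong also obtained $h(N)\le N^{1/4+o(1)}$. For each even $k\ge6$ they bounded $\rho_k(\alpha)$ by a fixed power of $\alpha$ with exponent greater than $k$. To my knowledge these are the best previous bounds, and all of them are polynomial.

### New results

**Theorem 1.** *For every $k\ge4$ there is $C_k$ such that, for all large $N$, the set $[N]$ has a colouring with at most*
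$$\exp\big(C_k(\log N)^{9/10}(\log\log N)^2\big)$$
*colours in which every $k$-AP receives at least $k-1$ distinct colours.*

One cannot replace $k-1$ by $k$, because any two positive integers up to $N/k$ begin a $k$-AP in $[N]$.

**Theorem 2.** *For every $k\ge4$ there is $c_k>0$ such that, for all small $\alpha>0$,*
$$\rho_k(\alpha)\le\exp\left(-c_k\frac{(\log(1/\alpha))^{10/9}}{(\log\log(1/\alpha))^{20/9}}\right).$$
*In particular, for every $C$ we have $\rho_k(\alpha)<\alpha^C$ once $\alpha$ is small enough.*

Theorem 2 is new for every even $k$, and the case $k=4$ answers Ruzsa's question. For odd $k$ the bound in [DTZ] is stronger.

**Corollary 3.** $h(N)=\exp((\log N)^{\Theta(1)})$.

*Proof.* The upper bound is Theorem 1 with $k=4$. The lower bound is a standard consequence of the theorem of Kelley and Meka [KM], which says that a 3-AP-free subset of $[N]$ has density at most $\exp(-c(\log N)^{1/12})$ for large $N$. Every 3-AP in $[\lfloor N/2\rfloor]$ extends to a 4-AP in $[N]$, so it cannot be monochromatic. Hence $h(N)\ge\exp(c'(\log N)^{1/12})$. ∎

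### The method

Lu and Peng [LP, Section 4] use the word $11101{*}01000$. It has no nondegenerate monochromatic 4-AP modulo 11, whichever value replaces the *wildcard* $*$. They fill the wildcard positions with another copy of the word and iterate. Thus each position takes its colour from the first copy in which it is not a wildcard.

We also start with a good partial colouring and fill its wildcards from other copies of itself. The rule "use the first available copy" does not control $ABBA$, because each of the two pairs may be a wildcard in the copy used by the other. We therefore replace the linear order on the copies by a tournament. This forces one of the two copies to see both pairs (Section 2).

The tournaments we need are those of Schütte's problem, constructed by Erdős [E]. Arrangements in which one of two parties must choose correctly are familiar from hat-guessing games [ABST].

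Partial colourings of the kind we need were introduced by Pach and Tomon [PT], building on Behrend [B] and on Alon, Moitra and Sudakov [AMS]. In Section 3 we give a multiscale version of their construction, which uses many fewer colours. Section 4 passes from colourings to uniform sets by the method of [DTZ].

The proofs of Theorems 1 and 2 are self-contained apart from textbook facts.

## 2. Filling wildcards along a tournament

Fix $k\ge4$. A *$k$-triple* is a set of three distinct integers contained in some $k$-AP. If $\{x,y,z\}$ is a $k$-triple, listed in any order, then
$$z=x+\theta(y-x),\qquad |\theta|\le k,\qquad k!\,\theta\in\mathbb Z. \tag{1}$$
If $z$ lies between $x$ and $y$, then also $1/k\le\theta\le1-1/k$.

A *template* with $r$ colours on an integer interval $I$ is a map $f:I\to[r]\cup\{*\}$ such that every $k$-triple in $I\setminus f^{-1}(*)$ receives three distinct colours. The elements of $f^{-1}(*)$ are its *wildcards*.

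**Lemma 4** (Erdős [E]). *For each $m\ge1$ there is a tournament on $L=8^m$ vertices with the following property. For every set $B$ of at most $m$ vertices, some vertex outside $B$ beats every vertex of $B$.*

*Proof.* It suffices to treat $|B|=m$. Orient the edges independently and uniformly at random. The probability that some $B$ fails is at most
$$L^m(1-2^{-m})^{L-m}\le\exp\big(m^2\log8-(4^m-1)\big)<1,$$
since $4^m-1\ge3m^2$ and $\log 8<3$. ∎

**Lemma 5** (Filling lemma). *Suppose $[2N]$ has a template $f$ with $r$ colours whose wildcards have density at most $\varepsilon$. Let $m\ge1$ be an integer with*
$$N(2\varepsilon\,8^m)^m<1. \tag{2}$$
*Then $[N]$ has a colouring with at most $8^mr$ colours in which every $k$-AP receives at least $k-1$ colours.*

*Proof.* Take the tournament of Lemma 4 on $[L]$, where $L=8^m$. Choose shifts $s_1,\dots,s_L\in[N]$ independently and uniformly. For $x\in[N]$, put
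$$B(x)=\{i\in[L]:f(x+s_i)=*\}.$$
For fixed $x$, the events $i\in B(x)$ are independent, and each has probability at most $2\varepsilon$. Thus $\Pr(|B(x)|\ge m)\le(2\varepsilon L)^m$. By (2), we can fix shifts such that $|B(x)|<m$ for every $x\in[N]$.

For each $x$, choose a vertex $i(x)\notin B(x)$ that beats every vertex of $B(x)$. Define
$$\chi(x)=\big(i(x),\ f(x+s_{i(x)})\big).$$

Suppose some $k$-AP receives at most $k-2$ colours. Then it contains either three terms of one colour or two disjoint monochromatic pairs.

In the first case, the three terms have a common index $i$. Their translates by $s_i$ form a monochromatic $k$-triple of non-wildcards, which is impossible.

In the second case, let the pairs be $\{x,y\}$, with index $i$, and $\{x',y'\}$, with index $j$. The vertices $i$ and $j$ cannot each beat the other. By symmetry, assume that $j$ does not beat $i$; this includes the case $i=j$. Since $j$ beats every vertex of $B(x')$, we have $i\notin B(x')$. Hence
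$$\{x+s_i,\ y+s_i,\ x'+s_i\}$$
is a $k$-triple of non-wildcards. But $f(x+s_i)=f(y+s_i)$, a contradiction. ∎

*Remark.* In the last step we also have $i\notin B(y')$. So, to exclude only $ABBA$, it suffices that every 4-AP of non-wildcards receives four colours. For each $\beta>0$, Pach and Tomon [PT, Theorem 6] give such partial colourings with $N^\beta$ colours and wildcard density at most $N^{-c(\beta)}$, where $c(\beta)>0$. Then (2) holds with a constant $m$, which already proves [DTZ, Conjecture 1.6]. The next section gives the quantitative bound.

## 3. A multiscale template

**Theorem 6.** *Fix $k\ge4$. Let $Q$ be large, put $\ell=\log Q$, and suppose $\log\ell\le t\le\ell/\log\ell$. Then $[Q]$ has a template with wildcard density at most $e^{-t}$ and with at most*
$$\exp\big(O_k(\ell^{4/5}t^{1/5}\log^2\ell)\big)$$
*colours.*

We will view integers as points of a high-dimensional cube. Given a $k$-triple of non-wildcards with a repeated colour, we trap its three points in successively smaller dyadic cubes. At each scale, convexity shows that certain labels of the points agree in most coordinates. A short error-detecting code then forces the two equally coloured points to have the same labels in every coordinate.

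### 3.1 Labels that prevent carries

Put $\lambda=1+1/k$. For $u\in(0,1)$, define
$$W(u)=\left\lfloor\log_\lambda\frac{u}{1-u}\right\rfloor.$$
The level sets of $W$ are intervals. For $0<\delta\le1/2$, the function $W$ takes $O_k(\log(1/\delta))$ values on $[\delta,1-\delta]$. Similar geometric partitions appear in [PT] and [SD].

For $u\in(0,1)\setminus\{1/2\}$, define
$$V(u)=\big(\lfloor2u\rfloor,\ W(\{2u\})\big),$$
where braces denote the fractional part. The level sets of $V$ are also intervals. We apply $W$ and $V$ to vectors coordinatewise.

**Lemma 7.** *Let $|\theta|\le k$.*

*(a) If $W(u)=W(v)$, then $u+\theta(v-u)\in(0,1)$.*

*(b) If $V(u)=V(v)$, then $u$, $v$ and $u+\theta(v-u)$ all lie in $(0,\frac12)$ or all lie in $(\frac12,1)$.*

*Proof.* (a) The product of $v/u$ and $(1-u)/(1-v)$ lies in $(\lambda^{-1},\lambda)$. The two factors are on the same side of 1, so each lies in this interval. It follows that $|v-u|<\min(u,1-u)/k$.

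(b) Apply (a) to $\{2u\}$ and $\{2v\}$. ∎

### 3.2 Collinear balanced vectors have almost the same labels

Let $0<\sigma\le1/8$. Call $u\in(0,1)^n$ *$\sigma$-balanced* if its distribution function $F_u(\tau)=\frac1n|\{i:u_i\le\tau\}|$ satisfies
$$|F_u(\tau)-\tau|\le\sigma^2\qquad\text{for all }\tau\in[0,1].$$
An open interval of length at most $2\sigma$ contains at most $(2\sigma+2\sigma^2)n\le4\sigma n$ coordinates of such a vector.

**Lemma 8.** *Let $u,v,w\in(0,1)^n$ be $\sigma$-balanced, with no coordinate equal to $1/2$. Suppose $v=(1-\theta)u+\theta w$, where $1/k\le\theta\le1-1/k$. Then any two of the words $V(u),V(v),V(w)$ differ in at most $K_k\sigma n\log(1/\sigma)$ positions, where $K_k$ depends only on $k$.*

*Proof.* Say that a coordinate $i$ *crosses* $\tau\in[0,1]$ if $\tau$ lies in the closed interval between $u_i$ and $w_i$. We first show that
$$\text{each }\tau\text{ is crossed by at most }(2k+8)\sigma n\text{ coordinates.} \tag{3}$$

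Let $\phi(s)=\max(\tau-s,0)$. For any $\sigma$-balanced $y$,
$$\left|\frac1n\sum_i\phi(y_i)-\frac{\tau^2}{2}\right|=\left|\int_0^\tau(F_y(s)-s)\,ds\right|\le\sigma^2.$$
Therefore the numbers
$$\gamma_i=(1-\theta)\phi(u_i)+\theta\phi(w_i)-\phi(v_i)$$
have sum at most $2\sigma^2n$. They are nonnegative because $\phi$ is convex. If $i$ crosses $\tau$, direct calculation gives
$$\gamma_i=\min\big((1-\theta)|u_i-\tau|,\ \theta|w_i-\tau|\big).$$
So a crossing coordinate with both $|u_i-\tau|\ge\sigma$ and $|w_i-\tau|\ge\sigma$ has $\gamma_i\ge\sigma/k$. There are at most $2k\sigma n$ such coordinates. Every other crossing coordinate has $u_i$ or $w_i$ in $(\tau-\sigma,\tau+\sigma)$, and there are at most $8\sigma n$ of these. This proves (3).

Now let $y,y'$ be two of the three vectors, and put
$$Z=(0,\sigma)\cup(\tfrac12-\sigma,\tfrac12+\sigma)\cup(1-\sigma,1).$$
At most $12\sigma n$ coordinates of $y$ lie in $Z$. Only $O_k(\log(1/\sigma))$ level intervals of $V$ meet $(0,1)\setminus Z$.

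If $y_i\notin Z$ and $V(y_i)\ne V(y_i')$, then an endpoint of one of these intervals lies in the closed interval between $y_i$ and $y_i'$. Hence $i$ crosses that endpoint. Summing (3) over the endpoints proves the lemma. ∎

### 3.3 Proof of Theorem 6

**Parameters.** Set
$$n=\lceil\ell^{4/5}t^{1/5}\rceil,\qquad J=\lceil2\ell/n\rceil,\qquad\sigma=(8t/n)^{1/4},$$
$$R=k!\,n,\qquad M=2^JR,\qquad M_j=M/2^j\quad(0\le j\le J).$$
For large $Q$ we have
$$n\le\ell,\qquad nJ\le3\ell,\qquad\sigma\le\tfrac18,\qquad\sigma^2\ge2/n,\qquad M^n\ge Q,\qquad\log M=O_k(\ell).$$

We first construct a template on $I=\{0,\dots,M^n-1\}$. Write $x\in I$ as $\sum_{i=1}^nx_iM^{i-1}$, with digits $0\le x_i<M$. For $0\le j\le J$, define $Y_j(x)\in(0,1)^n$ by
$$Y_j(x)_i=\frac{(x_i\bmod M_j)+\frac12}{M_j}=\frac{x_i+\frac12}{M_j}-\left\lfloor\frac{x_i}{M_j}\right\rfloor. \tag{4}$$
All coordinates lie in $[\frac1{2M},1-\frac1{2M}]$. For $j<J$ the number $M_j$ is even, so $Y_j(x)_i\ne1/2$, and
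$$\{2Y_j(x)_i\}=Y_{j+1}(x)_i,\qquad
\left\lfloor\frac{x_i}{M_{j+1}}\right\rfloor=2\left\lfloor\frac{x_i}{M_j}\right\rfloor+\lfloor2Y_j(x)_i\rfloor. \tag{5}$$

**Wildcards.** Declare $x$ a wildcard if $Y_j(x)$ fails to be $\sigma$-balanced for some $0\le j<J$.

Let $x$ be uniform in $I$ and fix $j$. The coordinates of $Y_j(x)$ are independent. Since $n$ divides $M_j$, we have $\Pr(Y_j(x)_i\le a/n)=a/n$ for $a=0,\dots,n$. Hoeffding's inequality gives
$$\Pr\big(|F_{Y_j(x)}(a/n)-a/n|>\sigma^2/2\big)\le2e^{-n\sigma^4/2}=2e^{-4t}.$$
If none of these deviations occurs for $1\le a\le n-1$, then $Y_j(x)$ is $\sigma$-balanced, by monotonicity and the inequality $1/n\le\sigma^2/2$. So the wildcard density in $I$ is at most
$$2nJe^{-4t}\le6\ell e^{-4t}\le\tfrac12e^{-t}. \tag{6}$$

**A code.** Let $\mathcal A$ be the set of all labels $V(Y_j(x)_i)$ that occur with $j<J$. By (5), $|\mathcal A|=O_k(\log M)=O_k(\ell)$. Put
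$$\Delta=\lceil K_k\sigma n\log(1/\sigma)\rceil=O_k(\sigma n\log\ell).$$
A Hamming ball of radius $\Delta$ in $\mathcal A^n$ has at most $(n|\mathcal A|)^\Delta$ elements. Greedy colouring therefore gives a function $g$ on $\mathcal A^n$, with at most $(n|\mathcal A|)^\Delta$ values, that separates any two distinct words at distance at most $\Delta$.

**Colours.** The colour $f(x)$ of a non-wildcard $x$ consists of:

- (i) the residues $x_i\bmod R$, for $1\le i\le n$;
- (ii) the word $W(Y_0(x))$;
- (iii) the values $g(V(Y_j(x)))$, for $0\le j<J$.

The logarithm of the number of colours is at most
$$O_k(n\log\ell)+J\Delta\log(n|\mathcal A|)=O_k(n\log\ell+\sigma\ell\log^2\ell).$$
Since $\sigma\ell\le8^{1/4}\ell^{4/5}t^{1/5}$, this is within the stated bound.

**The template property.** Suppose that $\{x,y,z\}\subseteq I$ is a $k$-triple of non-wildcards with $f(x)=f(y)$. Write $z=x+\theta(y-x)$ as in (1).

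*Step 1: there are no carries.* Put $z_i'=x_i+\theta(y_i-x_i)$. By (i), $k!$ divides $y_i-x_i$, so $z_i'$ is an integer. By (ii) and Lemma 7(a), $(z_i'+\frac12)/M\in(0,1)$, so $0\le z_i'<M$. Also $\sum_iz_i'M^{i-1}=z$. Uniqueness of base-$M$ expansions gives
$$z_i=x_i+\theta(y_i-x_i)\qquad\text{for all }i. \tag{7}$$

*Step 2: descent through the scales.* We prove by induction on $j=0,\dots,J$ that
$$\lfloor x_i/M_j\rfloor=\lfloor y_i/M_j\rfloor=\lfloor z_i/M_j\rfloor\qquad\text{for all }i. \tag{8}$$
For $j=0$ all these numbers are zero. Suppose (8) holds for some $j<J$. By (4), (7) and (8),
$$Y_j(z)=Y_j(x)+\theta\big(Y_j(y)-Y_j(x)\big). \tag{9}$$
Thus the three vectors are the images of $x,y,z$ under an affine map $\mathbb R\to\mathbb R^n$. In particular, the vector belonging to the middle integer is a convex combination of the other two, with both weights at least $1/k$.

All three vectors are $\sigma$-balanced. By Lemma 8, the words $V(Y_j(x))$ and $V(Y_j(y))$ are at distance at most $\Delta$. By (iii) they have the same value of $g$, so they are equal. Lemma 7(b) and (9) now give
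$$\lfloor2Y_j(x)_i\rfloor=\lfloor2Y_j(y)_i\rfloor=\lfloor2Y_j(z)_i\rfloor\qquad\text{for all }i.$$
By (5), this proves (8) for $j+1$.

*Step 3: conclusion.* Since $M_J=R$, (8) says that $x_i$ and $y_i$ have the same quotient on division by $R$. By (i) they have the same remainder. Hence $x=y$, a contradiction. So $f$ is a template on $I$.

Finally, $I$ contains $\lfloor M^n/Q\rfloor\ge M^n/(2Q)$ disjoint intervals of length $Q$. By (6), one of them has wildcard density at most $e^{-t}$. Restrict $f$ to that interval and translate it to $[Q]$. ∎

### 3.4 Proof of Theorem 1

Let $m=\lfloor\sqrt{\log_2N}\rfloor+1$. Apply Theorem 6 with $Q=2N$ and $t=4m$. We obtain a template with wildcard density at most $\varepsilon=e^{-4m}$ and with
$$r\le\exp\big(O_k((\log N)^{9/10}(\log\log N)^2)\big)$$
colours. Since $8e^{-4}<1/4$, we have $2\varepsilon8^m\le2^{-m}$. Hence
$$N(2\varepsilon8^m)^m\le N2^{-m^2}<1.$$
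Lemma 5 gives the required colouring, because the extra factor $8^m$ is $\exp(O(\sqrt{\log N}))$. ∎

## 4. Uniform sets with few progressions

We follow the strategy of [DTZ] and give the details in order to track the bounds. Fix $k\ge4$ and a large $N$. Let $\chi$ be the colouring from Theorem 1, translated to $\{0,\dots,N-1\}$.

### 4.1 A colouring of the circle

Put $D=k!$. For $z\in[0,1)$, write uniquely
$$DNz=N\,b(z)+a(z)+u(z),$$
where $b(z)\in\{0,\dots,D-1\}$, $a(z)\in\{0,\dots,N-1\}$ and $u(z)\in[0,1)$.

If $u(z)\notin[1/N,1-1/N]$, give $z$ a special colour $\Phi(z)=\circ$. Otherwise set
$$\Phi(z)=\Big(b(z),\ \ a(z)\bmod D,\ \ W\big(\tfrac{a(z)+1/2}{N}\big),\ \ W(u(z)),\ \ \chi(a(z))\Big).$$
Each colour class is a finite union of intervals. The first four entries take $O_k(\log^2N)$ values in total. So the number $r\ge2$ of colours of $\Phi$ satisfies
$$\log r=O_k\big((\log N)^{9/10}(\log\log N)^2\big). \tag{10}$$

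**Lemma 9.** *Let $z,w\in\mathbb R$ and $z_s=\{z+sw\}$ for $0\le s<k$. Suppose the colours $\Phi(z_s)$ take at most $k-2$ values, none of them $\circ$. Then $a(z_0)=a(z_1)$.*

*Proof.* Write $a_s=a(z_s)$ and $u_s=u(z_s)$. Choose $i\ne j$ with $\Phi(z_i)=\Phi(z_j)$, and put
$$\delta=\frac{a_j-a_i}{j-i},\qquad\gamma=\frac{u_j-u_i}{j-i}.$$
Then $\delta$ is an integer, because $D$ divides $a_j-a_i$. Since $b(z_i)=b(z_j)$, we have $DN(z_j-z_i)=(j-i)(\delta+\gamma)$. Also $z_j-z_i-(j-i)w$ is an integer, and $j-i$ divides $D$. Therefore $\delta+\gamma\equiv DNw\pmod N$. For every $s$, it follows that
$$a_s+u_s\equiv\big(a_i+(s-i)\delta\big)+\big(u_i+(s-i)\gamma\big)\pmod N.$$
By Lemma 7(a) with $\theta=(s-i)/(j-i)$, the first bracket lies in $\{0,\dots,N-1\}$ and the second lies in $(0,1)$. Hence $a_s=a_i+(s-i)\delta$.

If $\delta\ne0$, the $a_s$ form a $k$-AP on which $\chi$ takes at most $k-2$ values, contrary to the choice of $\chi$. So $\delta=0$. ∎

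### 4.2 The sets

Put $\kappa_s=(-1)^s\binom{k-1}{s}$. Choose a prime $q$ with $r^k<q\le2r^k$. We claim that there is a map $\xi$ from the colours of $\Phi$ to $\mathbb Z/q\mathbb Z$ such that
$$\sum_{s=0}^{k-1}\kappa_s\,\xi(\omega_s)\ne0
\quad\text{whenever }\omega_0,\dots,\omega_{k-1}\text{ include at least }k-1\text{ distinct colours.} \tag{11}$$

Choose $\xi$ uniformly at random. In each such tuple some colour occurs exactly once, and its coefficient is nonzero modulo $q$ because $q>2^k$. So the sum vanishes with probability $1/q$. There are at most $r^k<q$ tuples, and the claim follows from the union bound.

Let $0<\alpha<(2r)^{-k}$. Identify $\mathbb T=\mathbb R/\mathbb Z$ with $[0,1)$, and define $F:\mathbb T^2\to\{0,1\}$ by
$$F(z,y)=1\iff y\in\frac{\xi(\Phi(z))}{q}+[0,\alpha)\pmod1.$$
For a prime $P$, put
$$A_P=\{x\in\mathbb Z/P\mathbb Z:F(x/P,\ x^{k-2}/P)=1\}.$$
In what follows, $P\to\infty$ with all other parameters fixed.

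**The sets are uniform.** Put $\nu=k-2\ge2$ and $e(y)=e^{2\pi iy}$. For fixed integers $a,b$ with $b\ne0$, and large $P$,
$$\big\|e((ax+bx^\nu)/P)\big\|_{U^\nu}^{2^\nu}
=\mathbb E_{h_1,\dots,h_\nu}e(\nu!\,b\,h_1\cdots h_\nu/P)\le\frac{\nu-1}{P}. \tag{12}$$
The $U^\nu$ norm bounds the absolute value of the mean, and nontrivial linear characters have mean zero. So $(x/P,x^\nu/P)$ equidistributes in $\mathbb T^2$, by Weyl's criterion.

The function $F-\alpha$ is Riemann integrable, and its integral in $y$ is zero for every $z$. Given $\eta>0$, a suitable Fejér mean gives a trigonometric polynomial $G$ with $\|F-\alpha-G\|_{L^{2^\nu}(\mathbb T^2)}\le\eta$, all of whose terms have nonzero frequency in $y$.

By (12), $G(x/P,x^\nu/P)$ has $U^\nu$ norm $o(1)$. By Hölder's inequality, the $U^\nu$ norm is at most the $L^{2^\nu}$ norm. Applying this and equidistribution to the remainder gives $\limsup\|1_{A_P}-\alpha\|_{U^\nu}\le\eta$. Since $\eta$ was arbitrary,
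$$\|1_{A_P}-\alpha\|_{U^{k-2}}\to0.$$

**The sets have few progressions.** Suppose $x+sd\in A_P$ for $0\le s<k$, and put $z_s=\{(x+sd)/P\}$. The identity $\sum_s\kappa_s(x+sd)^{k-2}=0$ shows that
$$\frac1q\sum_s\kappa_s\,\xi(\Phi(z_s))$$
is within $2^{k-1}\alpha<1/q$ of an integer. So $\sum_s\kappa_s\xi(\Phi(z_s))=0$ in $\mathbb Z/q\mathbb Z$. By (11), the points $z_s$ receive at most $k-2$ colours. By Lemma 9, either some $z_s$ has colour $\circ$, or $a(z_0)=a(z_1)$.

For uniform $x,d$, each $z_s$ is uniform on $\{0,1/P,\dots,(P-1)/P\}$, and $z_0,z_1$ are independent. The colour $\circ$ has measure $2/N$, and each level set of $a$ has measure $1/N$. Therefore
$$\Lambda_k(A_P)\le\frac{2k+1}{N}+o(1).$$
We have proved that
$$\rho_k(\alpha)\le\frac{2k+1}{N}\qquad\text{whenever }0<\alpha<(2r)^{-k}. \tag{13}$$

### 4.3 Proof of Theorem 2

Given a small $\alpha$, put $T=\log(1/\alpha)$ and
$$N=\left\lfloor\exp\big(c\,T^{10/9}(\log T)^{-20/9}\big)\right\rfloor,$$
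where $0<c<1$. By (10), $k\log(2r)=O_k(c^{9/10}T)$. This is less than $T$ if $c$ is small enough in terms of $k$. Then (13) applies and gives the stated bound with $c_k=c/2$. ∎

## 5. Concluding remarks

Theorem 1 also settles the conjectures of [DTZ] for general one-dimensional patterns. A copy $x+a_1d,\dots,x+a_kd$ in $[N]$ of an integer pattern $a_1<\dots<a_k$ lies in a progression of length $a_k-a_1+1$ in $[N]$. Theorem 1 for that length excludes two disjoint monochromatic pairs in the copy. This proves [DTZ, Conjectures 1.14 and 1.21]. By [DTZ, Theorems 1.20 and 1.22], the analogue of Ruzsa's question therefore has an affirmative answer for every pattern with at least four points.

We do not claim that the exponent $9/10$ is optimal. We leave open whether $h(N)\le\exp(O(\sqrt{\log N}))$, which would match Behrend's construction. By Section 4, such a bound would give $\rho_4(\alpha)\le\alpha^{c\log(1/\alpha)}$.
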